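\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\newtheorem*{thmA}{Theorem \ref{main}}
\newtheorem*{thmB}{Theorem \ref{ample exists}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\Hom}{Hom}

\title[Towers with bounded Betti numbers]{Virtual fibring and towers of hyperbolic $3$-manifolds with bounded Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed hyperbolic $3$-manifold has a tower of finite covers in which the injectivity radius tends to infinity while the first Betti number, over any field, is eventually constant. The proof rests on a strengthening of virtual fibring: every such manifold has a finite cover in which each loop is homotopic into a fibre.
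\end{abstract}

\maketitle

\section{Introduction}

By the work of Agol \cite{Agol13}, a closed hyperbolic $3$-manifold $M$ has finite covers with arbitrarily large first Betti number. Call a tower of finite covers of $M$ \emph{exhaustive} if the injectivity radius tends to infinity along it. In an exhaustive tower the first Betti number is sublinear in the degree, by L\"uck's approximation theorem \cite{Lueck94,Farber} and the vanishing of the $L^2$-Betti numbers of $M$. Much less is known about how small it can be. Answering a question of Cooper, Calegari and Dunfield proved the following under number-theoretic conjectures, and Boston and Ellenberg removed the conjectures.

\begin{thm*}[\cite{CD,BE}]
There is a closed hyperbolic $3$-manifold with an exhaustive tower of regular covers, all of which are rational homology spheres.
\end{thm*}

This is a congruence tower, and the unconditional proof uses the fact that a pro-$p$ completion of the fundamental group happens to be analytic. The method applies to further special manifolds, but not to a general one. It leaves open whether \emph{every} closed hyperbolic $3$-manifold has an exhaustive tower with bounded first Betti number. We know of no earlier answer even for a single fibred manifold. We show that such a tower always exists, and that the torsion at each prime can be kept bounded as well.

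\begin{thmA}
Every closed hyperbolic $3$-manifold $M$ has a tower of finite covers $M\leftarrow M_1\leftarrow M_2\leftarrow\cdots$ such that
\begin{enumerate}
\item the injectivity radius of $M_n$ tends to infinity;
\item $b_1(M_n)=b_1(M_1)$ for all $n$;
\item for every prime $\ell$, the map $H_1(M_{n+1};\Z_{(\ell)})\to H_1(M_n;\Z_{(\ell)})$ is an isomorphism for all large $n$.
\end{enumerate}
\end{thmA}

For $n\geqslant1$ the map $M_{n+1}\to M_n$ is a composition of cyclic covers. We do not claim that $M_n\to M$ is regular, and we do not settle the corresponding question for regular towers.

Towers with bounded Betti numbers that are not exhaustive are much easier to find. Cyclic covers along a class with non-zero Alexander polynomial give examples; see \cite{CM} and \cite{Liu24}. In a different direction, Guo \cite{Guo} has constructed cofinal towers over certain cusped manifolds in which the torsion vanishes.

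The manifold $M_1$ comes from the following result, which may be of independent interest.

\begin{thmB}
Every closed hyperbolic $3$-manifold has a finite cover $M_1$ such that every class in $H_1(M_1;\R)$ is annihilated by some fibred class. In particular, $\pi_1(M_1)$ is the union of its fibre subgroups.
\end{thmB}

This also gives a short proof, for closed manifolds, of a stronger form of Liu's theorem \cite{Liu20} on Mahler measures of Alexander polynomials; see Theorem~\ref{liu strong}.

\subsection*{The method}
Our starting point is the idea of Kielak \cite{Kielak}. Vanishing of $L^2$-homology becomes, in one finite cover, vanishing of Novikov homology on an open set of characters whose closure contains all characters of the base. For $3$-manifolds this surrounds every cohomology class of the base by fibred classes. We apply it to differences of two surfaces which are far apart but are crossed by the same flow line. The outcome is a cover in which no hyperplane of characters can avoid the fibred ones. This is Theorem~\ref{ample exists}.

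The arguments of Agol \cite{Agol08} and Kielak descend a RFRS tower, in which a loop is unwrapped once it becomes visible in rational homology. That process makes the Betti number grow. We descend in a similar way, but detect loops by torsion. A mod $p$ eigenvector of the monodromy of a fibration defines a character of a cyclic cover. This character has one free parameter, and for a generic value its kernel has no new homology.

The construction fails for a loop on which the monodromy acts only through roots of unity, as happens in $\Sigma\times S^1$. Theorem~\ref{ample exists} rules this out. It implies that no Alexander polynomial of any further cover has a cyclotomic factor. Consequently, for a generic fibration, only boundedly many eigenvalues of the monodromy are roots of unity.

\subsection*{The tools}
Besides virtual fibring and virtual retractions, we use the results of Fried and Mosher on suspension flows and McMullen's comparison of the Alexander and Thurston norms. We also use two arithmetic theorems, due to Laurent and Perucca. All of these are stated in Section~\ref{sec prelim}.

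\section{Preliminaries}\label{sec prelim}

From now on $M$ is a closed, connected, oriented hyperbolic $3$-manifold and $G=\pi_1(M)$. Covers are finite and connected unless we say otherwise. We write
\[
H_M=H_1(M;\Z)/\text{torsion},\qquad F_M=\ker(G\to H_M).
\]
We identify $H^1(M;\R)$ with $H_2(M;\R)$ by Poincar\'e duality.

\subsection{Virtual fibring}
Let $x$ denote the Thurston norm \cite{Thurston}. It is multiplied by the degree under pullback to a cover \cite[Corollary 6.13]{Gabai}. A \emph{fibred cone} is the open cone over a fibred face of the unit ball, and a real class is \emph{fibred} if it lies in a fibred cone. Fibred classes pull back to fibred classes.

A primitive integral fibred class $\theta$ has a connected fibre $\Sigma_\theta$, with $\pi_1(\Sigma_\theta)=\ker(\theta\colon G\to\Z)$. An element $g\in G$ acts by conjugation on $H_1(\Sigma_\theta)$ as $T_\theta^{\theta(g)}$, where $T_\theta$ is the homological monodromy.

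\begin{lem}\label{additive}
Let $C$ be a fibred cone. If $x(\phi+\phi')=x(\phi)+x(\phi')$ and $\phi+\phi'\in\overline C$, then $\phi,\phi'\in\overline C$.
\end{lem}
\begin{proof}
There is a linear functional $L\leqslant x$ which agrees with $x$ exactly on $\overline C$. The hypotheses give $L(\phi)+L(\phi')=x(\phi)+x(\phi')$.
\end{proof}

\begin{thm}[\cite{Agol08,Agol13,HW}]\label{special}
The group $G$ is virtually RFRS, and each quasiconvex subgroup of $G$ is a retract of a subgroup of finite index. The manifold $M$ has a fibred cover with $b_1\geqslant2$.
\end{thm}

Applying \cite[Theorem 6.2]{Kielak} to a cover with RFRS fundamental group gives the next statement. Kielak deduces it from his theorem on Novikov homology \cite[Theorem 5.2]{Kielak}. It is a uniform version of the main result of \cite{Agol08}; see also \cite[Corollary 5.2]{FV}.

\begin{thm}\label{uniform}
There is a cover $p\colon M'\to M$ such that, for every $\phi\in H^1(M;\Z)$, the class $p^*\phi$ lies in the closure of a fibred cone of $M'$.
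\end{thm}

\subsection{Suspension flows}

\begin{thm}[Fried \cite{Fried79,Fried82}]\label{fried}
Each fibred cone $C$ has an associated pseudo-Anosov suspension flow $\Phi$ with the following properties.
\begin{enumerate}
\item Every primitive integral class in $C$ is represented by a fibration whose fibres are cross-sections of $\Phi$.
\item A class $c\in H_1(M;\R)$ is non-negative on $C$ if and only if it is a finite non-negative combination of closed orbits of $\Phi$.
\end{enumerate}
\end{thm}

By duality, $\overline C$ consists of the classes that are non-negative on all closed orbits. The lift of $\Phi$ to a cover is the flow associated with the fibred cone containing the pullback of $C$.

The next result is the Transverse Surface Theorem. The flow $\Phi^\sharp$ in it is a dynamic blow-up of $\Phi$.

\begin{thm}[Mosher \cite{Mosher}; see also \cite{Landry}]\label{mosher}
Every non-zero integral class in $\overline C$ is represented by a norm-minimising surface positively transverse to a flow $\Phi^\sharp$ with the following property. There is a map $M\to M$, homotopic to the identity, which sends orbits of $\Phi^\sharp$ to orbits of $\Phi$ preserving their direction, and under which every closed orbit of $\Phi$ is covered by a closed orbit of $\Phi^\sharp$.
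\end{thm}

\subsection{The Alexander polynomial}
Suppose that $b_1(M)\geqslant2$, and let $\Delta\in\Z[H_M]$ be the multivariable Alexander polynomial. We write $z^h$ for the monomial corresponding to $h\in H_M$, and regard $\Delta$ as a function on the torus $\Hom(H_M,\C^\times)$. For $\theta\in H^1(M;\Z)$ and $t\in\C^\times$, let $t^\theta$ be the character $h\mapsto t^{\theta(h)}$.

\begin{thm}[\cite{McMullen}; see also {\cite[Section 3]{Liu24}}]\label{alexander}
Suppose that $M$ is fibred and $b_1(M)\geqslant2$.
\begin{enumerate}
\item For every fibred class $\phi$, the length of the image under $\phi$ of the Newton polytope of $\Delta$ is $x(\phi)$.
\item For every primitive integral fibred class $\theta$, the characteristic polynomial of $T_\theta$ on $H_1(\Sigma_\theta;\Q)$ is $(t-1)^2\Delta(t^\theta)$, up to a unit of $\Z[t^{\pm1}]$.
\end{enumerate}
\end{thm}

\subsection{Arithmetic}
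A \emph{torsion coset} in a complex algebraic torus is a translate of a subtorus by a point of finite order.

\begin{thm}[Laurent \cite{Laurent}]\label{laurent}
The points of finite order on a closed subvariety $V$ of a torus lie in finitely many torsion cosets contained in $V$.
\end{thm}

The following is the case of the multiplicative group in the main theorem of \cite{Perucca}.

\begin{thm}\label{perucca}
Let $E$ be a number field, let $\lambda\in E^\times$ have infinite order, and let $q$ be a positive integer. The primes $\mathfrak p$ of $E$ for which the order of $\lambda$ modulo $\mathfrak p$ is coprime to $q$ contain a set of positive Dirichlet density. In particular, infinitely many of them have degree one.
\end{thm}

\section{Amply fibred manifolds}

\subsection{Generalities}

\begin{dfn}
We say that $M$ is \emph{amply fibred} if for every $c\in H_1(M;\R)$ there is a fibred class $\phi$ with $\phi(c)=0$.
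\end{dfn}

\begin{lem}\label{ample basic}
Let $M$ be amply fibred. Then every cover of $M$ is amply fibred, $b_1(M)\geqslant3$, and every element of $G$ lies in a fibre subgroup.
\end{lem}
\begin{proof}
Given a homology class of a cover, pull back a fibred class that annihilates its image in $M$.

The manifold $M$ is fibred, so $b_1(M)\geqslant 1$. If $b_1(M)=1$, the hyperplane $\{0\}$ contains no fibred class. If $b_1(M)=2$, the same holds for the line spanned by a boundary ray of a fibred cone.

Finally, a rational subspace that meets an open cone contains an integral point of that cone.
\end{proof}

\subsection{Pairs of surfaces}Let $S\subset M$ be an embedded co-oriented surface whose components are quasi-Fuchsian. By a \emph{plane} of $S$ we mean a component of its preimage in $\HH^3$. The image of a plane $P$ in a cover of $M$ is a component of the preimage of $S$, which we denote by $S_P$.

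\begin{lem}\label{far planes}
There is a constant $D$ with the following property. For any planes $P,P'$ of $S$ at distance at least $D$, there is a subgroup $G'\leqslant G$ of finite index such that
\[
x([S_P]-[S_{P'}])=x([S_P])+x([S_{P'}])
\]
in every cover whose fundamental group is contained in $G'$.
\end{lem}
\begin{proof}
Let $G_P$ and $G_{P'}$ be the stabilisers. Each plane lies at bounded Hausdorff distance from the convex hull of its limit set. Let $\sigma$ be the shortest segment between the two hulls.

A reduced word in $G_P*G_{P'}$ determines a piecewise geodesic path. It alternates between translates of $\sigma$ and segments in translates of the hulls. The latter have length at least the systole of $M$, and all angles are at least $\pi/2$. If $\sigma$ is long enough, such paths are uniform quasigeodesics. So, for large $D$, the group $J=\langle G_P,G_{P'}\rangle$ is the free product $G_P*G_{P'}$ and is quasiconvex.

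By Theorem~\ref{special}, $J$ is a retract of a subgroup $G'$ of finite index. In the corresponding cover $M'$, the surfaces $S_P$ and $S_{P'}$ have fundamental groups $G_P$ and $G_{P'}$. Let $Y$ consist of $S_P$ and $S_{P'}$ joined by an arc. The retraction is induced by a map $M'\to Y$ whose restrictions to the two surfaces are homotopic to their inclusions.

Take a surface in $M'$ representing $[S_P]-[S_{P'}]$. Map it to $Y$, and compress it along the preimage of the midpoint of the arc. This does not increase its complexity $\chi_-$. The result splits into a part mapping to $S_P$ with total degree $1$ and a part mapping to $S_{P'}$ with total degree $-1$. Kneser's inequality now gives
\[
x([S_P]-[S_{P'}])\geqslant|\chi(S_P)|+|\chi(S_{P'})|.
\]
Thus $S_P\cup-S_{P'}$ is norm-minimising in $M'$, and so is its preimage in any further cover. By the triangle inequality, any union of components of a norm-minimising surface is norm-minimising. The lemma follows.
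\end{proof}

\begin{prop}\label{orbits}
Suppose that $b_1(M)\geqslant2$, and let $C$ be a fibred cone with flow $\Phi$. There is a cover $M'$ with the following property, where $C'$ is the fibred cone containing the pullback of $C$. For every closed orbit $\gamma$ of the lifted flow there are integral classes $\phi,\phi'\in\overline{C'}$ such that
\[
\phi(\gamma)>0,\qquad\phi'(\gamma)>0,\qquad x(\phi-\phi')=x(\phi)+x(\phi').
\]
\end{prop}
\begin{proof}
Intersecting $C$ with a rational plane, we find non-zero integral classes $\phi_1,\phi_2\in\partial C$ with $\phi_1+\phi_2\in C$. Let $S_i$ and $\Phi_i$ be the surface and the flow that Theorem~\ref{mosher} provides for $\phi_i$.

In any cover, each component of the preimage of $S_i$ has non-negative intersection number with every closed orbit. Its class therefore lies in the closure of the corresponding fibred cone. In particular, no component of $S_i$ is a fibre, since otherwise $\phi_i$ would lie in $C$. As $S_i$ is norm-minimising, its components are incompressible and none is null-homologous. By the theorem of Bonahon and Thurston \cite{Bonahon}, they are quasi-Fuchsian.

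Let $D$ satisfy Lemma~\ref{far planes} for both $S_1$ and $S_2$. Let $\delta>0$ be a lower bound for the distance between distinct planes of $S_i$, for $i=1,2$. Fix an integer $n\geqslant 2+D/\delta$.

\smallskip
We claim that there is a constant $L$ with the following property. Let $\tilde\gamma\subset\HH^3$ be a lift of a closed orbit of $\Phi$. Then, for some $i$, a lifted closed orbit of $\Phi_i$ mapping onto $\tilde\gamma$ crosses two planes $P,P'$ of $S_i$ with
\begin{equation}\label{good pair}
D\leqslant d(P,P')\leqslant L.
\end{equation}

To see this, choose continuous functions $f_i\colon\HH^3\to\R$ with $f_i(gy)=f_i(y)+\phi_i(g)$. The intersection number of a path with the planes of $S_i$ differs from the increment of $f_i$ along the path by a bounded amount. Since $\phi_1+\phi_2\in C$, the function $f_1+f_2$ tends to infinity along the lifted orbits of $\Phi$, uniformly in the starting point. Also, the lifts of the maps in Theorem~\ref{mosher} move points a bounded distance.

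Hence there is a time $\tau$, independent of $\tilde\gamma$, for which the following holds. Given a segment of $\tilde\gamma$ of duration $\tau$, there is an $i$ such that the corresponding segment of the orbit of $\Phi_i$ has intersection number at least $n$ with the planes of $S_i$. This segment has uniformly bounded diameter. All its crossings are positive, so the planes it crosses are distinct and nested. The first and the last of them satisfy \eqref{good pair} for a uniform $L$. This proves the claim.

\smallskip
There are only finitely many $G$-orbits of pairs of planes of $S_1$, or of $S_2$, satisfying \eqref{good pair}. Apply Lemma~\ref{far planes} to one pair from each orbit. Choose a normal subgroup of finite index in $G$ contained in all the resulting subgroups, and let $M'$ be the corresponding cover. By normality, the equality of Lemma~\ref{far planes} holds in $M'$ for every pair satisfying \eqref{good pair}.

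Now let $\gamma$ be a closed orbit in $M'$. Apply the claim to a lift of $\gamma$, and put $\phi=[S_P]$ and $\phi'=[S_{P'}]$. Both classes lie in $\overline{C'}$. A positive multiple of $\gamma$ is homotopic to a closed orbit of the lift of $\Phi_i$. That orbit meets both surfaces, and only positively. So $\phi(\gamma)>0$ and $\phi'(\gamma)>0$.
\end{proof}

\subsection{Existence}

\begin{thm}\label{ample exists}
Every closed hyperbolic $3$-manifold has an amply fibred finite cover.
\end{thm}
\begin{proof}
By Theorem~\ref{special} we may assume that $M$ is oriented and fibred, with $b_1(M)\geqslant2$. Let $M'$ and $C'$ be as in Proposition~\ref{orbits}. Let $p\colon M''\to M'$ be the cover given by Theorem~\ref{uniform}. We show that $M''$ is amply fibred.

Suppose that no fibred class annihilates $c\in H_1(M'';\R)$. Then $c$ has constant non-zero sign on each fibred cone of $M''$. Replacing $c$ by $-c$ if necessary, we may assume that $p_*c$ is positive on $C'$. By Theorem~\ref{fried}, $p_*c$ is a non-negative combination of closed orbits. Some orbit $\gamma$ occurs in it with a positive coefficient.

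Let $\phi,\phi'$ be the classes that Proposition~\ref{orbits} gives for $\gamma$. They are non-negative on every closed orbit and positive on $\gamma$. Therefore
\[
(p^*\phi)(c)>0>(-p^*\phi')(c).
\]
By the choice of $M''$, the class $p^*\phi-p^*\phi'$ lies in the closure of a fibred cone $C''$. Its norm is the sum of the norms of $p^*\phi$ and $-p^*\phi'$. By Lemma~\ref{additive}, both of these classes lie in $\overline{C''}$. So $c$ takes both signs on $C''$, a contradiction.
\end{proof}

\section{Generic fibrations}

In this section $M$ is amply fibred. We write $H=H_M$ and $b=b_1(M)$, so that $b\geqslant3$.

\subsection{Roots of unity}

\begin{lem}\label{no binomial}
The polynomial $\Delta$ is non-zero, and has no factor $z^h-\lambda$ in $\C[H]$ with $h\neq0$ and $\lambda\in\C^\times$.
\end{lem}
\begin{proof}
Theorem~\ref{alexander}(2) shows that $\Delta\neq0$. Suppose that there is such a factor. Newton polytopes add under multiplication. So Theorem~\ref{alexander}(1) gives a seminorm $x'$ with
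\[
x(\phi)=|\phi(h)|+x'(\phi)
\]
for all fibred $\phi$. Choose a fibred class $\phi_0$ with $\phi_0(h)=0$. Near $\phi_0$ the norm $x$ is linear, so both convex summands must be affine there. But $|\phi(h)|$ is not.
\end{proof}

\begin{dfn}
A class in $H_1(\Sigma_\theta;\Q)$ is \emph{cyclotomic} if it is annihilated by a product of cyclotomic polynomials in $T_\theta$.
\end{dfn}

The cyclotomic classes form a $T_\theta$-invariant subspace. Its dimension is the number of eigenvalues of $T_\theta$ that are roots of unity, counted with multiplicity.

\begin{lem}\label{bounded cyclotomic}
Let $C_0$ be a non-empty open cone contained in a fibred cone. There is an integer $B$ with the following property. For every finite set $\mathcal E\subset H\smallsetminus\{0\}$ there is a primitive integral class $\theta\in C_0$, non-zero on every element of $\mathcal E$, whose cyclotomic subspace has dimension at most $B$.
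\end{lem}
\begin{proof}
By Theorem~\ref{laurent}, the zeros of $\Delta$ of finite order lie in finitely many torsion cosets on which $\Delta$ vanishes. A coset of codimension one would give a factor excluded by Lemma~\ref{no binomial}. So each coset has codimension at least two. Hence there are finitely many pairs $h_j,k_j\in H$, each pair linearly independent, such that every zero $\omega$ of finite order satisfies $\omega(h_j)=\omega(k_j)=1$ for some $j$.

Fix $j$, and fix a norm on $H^1(M;\R)$. For $d\geqslant1$, consider the integral classes $\theta$ of norm at most $X$ for which $(\theta(h_j),\theta(k_j))$ is a non-zero element of $d\Z^2$. There are $O(X^2/d^2)$ possible values of this pair, and each is attained $O(X^{b-2})$ times. The implied constants do not depend on $d$.

The series $\sum d^{-2}$ converges, and the primitive classes in $C_0$ have positive density in $H^1(M;\Z)$. So there is an integer $B_0$ such that the set $\Theta$ of primitive classes $\theta\in C_0$ satisfying
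\[
1\leqslant\gcd\big(\theta(h_j),\theta(k_j)\big)\leqslant B_0\quad\text{for all }j
\]
has positive lower density.

Let $\Xi$ be the finite set of characters of $H$ of order at most $B_0$. If $\theta\in\Theta$ and $\zeta$ is a root of unity with $\Delta(\zeta^\theta)=0$, then the order of $\zeta$ divides one of the greatest common divisors above. Hence $\zeta^\theta\in\Xi$. Since $\theta$ is primitive, different roots of unity give different characters.

For $\omega\in\Xi$, expand $u\mapsto\Delta(\omega e^u)$ as a power series in $u\in H^1(M;\C)$. Let $Q_\omega$ be its non-zero homogeneous term of lowest degree $d_\omega$. If $\zeta^\theta=\omega$ and $Q_\omega(\theta)\neq0$, then $\Delta(t^\theta)$ vanishes at $\zeta$ to order exactly $d_\omega$.

The integral zeros of a non-zero polynomial have density zero. So some $\theta\in\Theta$ is non-zero on $\mathcal E$ and satisfies $Q_\omega(\theta)\neq0$ for all $\omega\in\Xi$. By Theorem~\ref{alexander}(2), we may take $B=2+\sum_{\omega\in\Xi}d_\omega$.
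\end{proof}

\subsection{Detecting loops}
The group $F_M$ is contained in every fibre subgroup, with infinite index. In particular it is free.

\begin{prop}\label{detect}
Let $y_1,\dots,y_r$ be non-zero classes in $H_1(F_M;\Z)$. There is a primitive integral fibred class $\theta$ such that the image of each $y_j$ in $H_1(\Sigma_\theta;\Q)$ is not cyclotomic.
\end{prop}
\begin{proof}
Fix a fibred cone $C$ with flow $\Phi$. Choose a basis $\theta_1,\dots,\theta_b$ of $H^1(M;\R)$ consisting of primitive integral classes in $C$. Put
\[
C_0=\Big\{\sum_i a_i\theta_i \;\Big|\; 0<a_i<2a_j\text{ for all }i,j\Big\},
\]
and let $B$ be given by Lemma~\ref{bounded cyclotomic}.

Let $\widehat M$ be the infinite cover of $M$ with fundamental group $F_M$, and let $\widehat\Sigma$ be the orbit space of the lifted flow. The group $H$ acts on $\widehat\Sigma$. For every primitive integral $\theta\in C$, the fibre $\Sigma_\theta$ is a cross-section. It follows that $\widehat M\cong\widehat\Sigma\times\R$, and that $\widehat\Sigma$ is a regular cover of $\Sigma_\theta$ with deck group $\ker(\theta|_H)\cong\Z^{b-1}$.

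Since $b-1\geqslant2$, the surface $\widehat\Sigma$ has one end. It is therefore exhausted by compact subsurfaces with connected boundary. So the intersection form on $H_1(\widehat\Sigma)=H_1(F_M)$ is non-degenerate.

Represent $y_j$ by a cycle, and choose a cycle $y_j'$ with $y_j\cdot y_j'\neq0$. The infinite group $\ker(\theta_1|_H)$ acts properly on $\widehat\Sigma$. So it contains elements $h_0,\dots,h_B$ such that, for each $j$, the $B+1$ translates $h_a(y_j\cup y_j')$ are pairwise disjoint. Let $Z\subset\widehat\Sigma$ be a compact set containing all these translates.

\smallskip
We claim that there is a finite set $\mathcal E\subset H\smallsetminus\{0\}$ containing every non-zero $h$ for which $hZ\cap Z\neq\emptyset$ and $\theta(h)=0$ for some $\theta\in C_0$.

By Theorem~\ref{fried}(1), there are continuous functions $f_i\colon\widehat M\to\R$ which increase along the flow and satisfy $f_i(hy)=f_i(y)+\theta_i(h)$. Choose a compact set $\widetilde Z\subset\widehat M$ mapping onto $Z$. Let $R$ bound the oscillation of every $f_i$ on $\widetilde Z$.

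If $hZ\cap Z\neq\emptyset$, then some flow line meets both $\widetilde Z$ and $h\widetilde Z$. After replacing $h$ by $-h$ if necessary, we obtain $\theta_i(h)\geqslant-R$ for all $i$. If also $\theta(h)=0$ for some $\theta\in C_0$, then $\theta_i(h)\leqslant2bR$ for all $i$. This proves the claim.

\smallskip
Let $\theta$ be the class that Lemma~\ref{bounded cyclotomic} gives for $\mathcal E$. No non-trivial deck transformation of $\widehat\Sigma\to\Sigma_\theta$ takes a point of $Z$ into $Z$. So intersection numbers of cycles in $Z$ are the same in $\Sigma_\theta$ as in $\widehat\Sigma$.

Pairing with the cycles $h_ay_j'$ shows that the images of $h_0y_j,\dots,h_By_j$ in $H_1(\Sigma_\theta;\Q)$ are linearly independent. These images are obtained from the image of $y_j$ by applying powers of $T_\theta$. If the image of $y_j$ were cyclotomic, all $B+1$ of them would be. This contradicts the choice of $B$.
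\end{proof}

\section{Covers with no new homology}

\subsection{Neutral covers}
Fix a finite non-empty set $\cL$ of primes.

\begin{dfn}
A cover $M'\to M$ is \emph{$\cL$-neutral} if, for every $\ell\in\cL$, its degree is prime to $\ell$ and $b_1(M';\F_\ell)=b_1(M;\F_\ell)$.
\end{dfn}

Compositions of $\cL$-neutral covers are $\cL$-neutral.

\begin{lem}\label{neutral basic}
An $\cL$-neutral cover induces an isomorphism on $H_1(-;\Z_{(\ell)})$ for every $\ell\in\cL$. In particular, $b_1(M')=b_1(M)$ and $F_{M'}=F_M\cap\pi_1(M')$.
\end{lem}
\begin{proof}
The transfer shows that the induced map is a split epimorphism. Its kernel is a finitely generated $\Z_{(\ell)}$-module whose reduction modulo $\ell$ is zero, so the kernel is zero. Hence the cover also induces an isomorphism on $H_1(-;\Q)$, and the last two assertions follow.
\end{proof}

\begin{lem}\label{cyclic}
Let $\theta$ be a primitive integral fibred class on $M$. There is a positive integer $q$ such that the $m$-fold cyclic cover along $\theta$ is $\cL$-neutral whenever $m$ is coprime to $q$.
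\end{lem}
\begin{proof}
Let $q$ be divisible by every $\ell\in\cL$, and by the order of $T_\theta$ on each $H_1(\Sigma_\theta;\F_\ell)$. If $m$ is coprime to $q$, then $T_\theta^m$ and $T_\theta$ generate the same group of automorphisms of $H_1(\Sigma_\theta;\F_\ell)$. So they have the same coinvariants. The first $\F_\ell$-Betti number of a mapping torus is one more than the dimension of these coinvariants.
\end{proof}

\subsection{Torsion characters}

\begin{lem}\label{eigen}
Let $T$ be an automorphism of a finitely generated free abelian group $A$. Suppose that $y\in A$ is not annihilated by any product of cyclotomic polynomials in $T$. Then there is an integer $k\geqslant1$ with the following property. For every positive integer $q$ there are arbitrarily large primes $p$ admitting an epimorphism $\psi\colon A\to\Z/p^k$ and a unit $\mu\in(\Z/p^k)^\times$ such that
\[
\psi\circ T=\mu\psi,\qquad\psi(y)\neq0,
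\]
and the order of $\mu$ is coprime to $q$.
\end{lem}
\begin{proof}
The minimal polynomial of $T$ at $y$ has a root $\lambda\neq0$ which is not a root of unity. Put $E=\Q(\lambda)$. The component of $y$ in the generalised $\lambda$-eigenspace of $A\otimes E$ is non-zero. Project to a Jordan block in which $y$ survives, and pass to a quotient of that block. This gives $k\geqslant1$ and an epimorphism of $E[t]$-modules
\[
\pi\colon A\otimes E\to E[t]/(t-\lambda)^k,\qquad\pi(y)=c\,(t-\lambda)^{k-1},\quad c\in E^\times,
\]
where $t$ acts on the source as $T$.

For a prime $\mathfrak p$ of $E$, let $O_{\mathfrak p}$ denote the completed local ring. For all but finitely many $\mathfrak p$, the elements $c$ and $\lambda$ are units of $O_{\mathfrak p}$, and the $O_{\mathfrak p}$-span of $\pi(A)$ is $O_{\mathfrak p}[t]/(t-\lambda)^k$. By Theorem~\ref{perucca}, infinitely many such $\mathfrak p$ satisfy $O_{\mathfrak p}=\Z_p$ with $p\nmid q$, and are such that the order $m_0$ of $\lambda$ modulo $\mathfrak p$ is coprime to $q$.

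For such a prime put $\mu=\lambda+p\in\Z/p^k$. Substituting $\mu$ for $t$ gives a ring epimorphism $\Z_p[t]/(t-\lambda)^k\to\Z/p^k$. Let $\psi$ be its composite with $\pi|_A$. Then $\psi$ is onto, $\psi\circ T=\mu\psi$, and $\psi(y)=cp^{k-1}\neq0$. The order of $\mu$ divides $m_0p^{k-1}$.
\end{proof}

\begin{prop}\label{unwrap}
Let $\theta$ be a primitive integral fibred class on $M$, and let $u\in\pi_1(\Sigma_\theta)$ be an element whose homology class is not cyclotomic. Then every cover $M'$ of $M$ has an $\cL$-neutral cover $M''\to M'$ such that $\pi_1(M'')$ contains no $G$-conjugate of $u$.
\end{prop}
\begin{proof}
Write $N=\pi_1(\Sigma_\theta)$, $G'=\pi_1(M')$ and $N'=N\cap G'$. Then $G'=N'\rtimes\langle s\rangle$ for some $s$, and $N'$ is the fundamental group of the fibre of the induced fibration of $M'$. Let $d$ be the number of generators in some generating set of $N'$. Let $q$ be the integer that Lemma~\ref{cyclic} gives for this fibration.

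Apply Lemma~\ref{eigen} to the class of $u$ in $H_1(\Sigma_\theta;\Z)$. We obtain $k$, and then $p$, $\psi$ and $\mu$. We choose $p$ so large that
\begin{equation}\label{large p}
p\notin\cL,\qquad p>[N:N'],\qquad \log p>kd\sum_{\ell\in\cL}\log\ell.
\end{equation}
We regard $\psi$ as a homomorphism on $N$. Its restriction to $N'$ is still onto.

Let $m$ be the order of $\mu$, and put $K=N'\rtimes\langle s^m\rangle$. By Lemma~\ref{cyclic}, the cover of $M'$ corresponding to $K$ is $\cL$-neutral. Conjugation by $s^m$ preserves $\psi$. So for each $a\in\Z/p^k$ there is an epimorphism
\[
\psi_a\colon K\to\Z/p^k,\qquad\psi_a|_{N'}=\psi|_{N'},\quad\psi_a(s^m)=a.
\]

No $G$-conjugate of $u$ lies in $\ker\psi_a$. Indeed, such a conjugate would lie in $N\cap K=N'$, and
\[
\psi(gug^{-1})=\mu^{\theta(g)}\psi(u)\neq0\quad\text{for all }g\in G.
\]
It remains to choose $a$ so that $\ker\psi_a$ and $K$ have the same first $\F_\ell$-Betti number for all $\ell\in\cL$.

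\smallskip
Fix $\ell\in\cL$. By Shapiro's lemma,
\[
H_1(\ker\psi_a;\overline\F_\ell)=\bigoplus_\chi H_1(K;\chi\circ\psi_a),
\]
where $\chi$ runs over the characters $\Z/p^k\to\overline\F_\ell^{\,\times}$. The trivial character contributes $H_1(K;\overline\F_\ell)$. For non-trivial $\chi$, call $a$ \emph{bad for $\chi$} if the summand of $\chi$ is non-zero.

Suppose that $\chi$ has order $p^j$, where $1\leqslant j\leqslant k$. The character $\chi\circ\psi$ is non-trivial on $N'$, so $H_0(N';\chi\circ\psi)=0$. By the Wang sequence, $H_1(K;\chi\circ\psi_a)$ is the space of coinvariants of $s^m$ on $H_1(N';\chi\circ\psi)$.

The latter vector space has dimension at most $d$. The element $s^m$ acts on it as $\chi(a)$ times an operator that does not depend on $a$. So at most $d$ values of $\chi(a)$ give non-zero coinvariants. The proportion of elements $a$ that are bad for $\chi$ is therefore at most $d/p^j$.

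The Frobenius automorphism of $\overline\F_\ell$ shows that $\chi$ and $\chi^\ell$ have the same bad elements. Each orbit of $\chi\mapsto\chi^\ell$ on non-trivial characters has size at least the order of $\ell$ modulo $p$. This order exceeds $\log p/\log\ell$. So the characters of order $p^j$ form at most $p^j\log\ell/\log p$ orbits.

Summing over these orbits, over $j$ and over $\ell$, we find that the proportion of elements $a$ that are bad for some character is at most
\[
kd\sum_{\ell\in\cL}\frac{\log\ell}{\log p}.
\]
By \eqref{large p} this is less than $1$. Choose an $a$ that is not bad for any character, and let $M''$ correspond to $\ker\psi_a$.
\end{proof}

\section{The main results}

\begin{prop}\label{avoid}
Let $M$ be amply fibred, let $\cL$ be a finite non-empty set of primes, and let $\cG\subset G\smallsetminus\{1\}$ be finite. There is an $\cL$-neutral cover $M'\to M$ such that $\pi_1(M')$ contains no $G$-conjugate of an element of $\cG$.
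\end{prop}
\begin{proof}
We will use the following reduction twice. Let $M'\to M$ be $\cL$-neutral. The conjugates of elements of $\cG$ that lie in $\pi_1(M')$ form finitely many conjugacy classes of $\pi_1(M')$. Let $\cG'$ be a set of representatives. Since $M'$ is amply fibred, it suffices to prove the proposition for $M'$ and $\cG'$.

Choose a primitive integral fibred class $\theta$ that is non-zero on all elements of $\cG\smallsetminus F_M$. By Lemma~\ref{cyclic}, the cyclic cover along $\theta$ of sufficiently large prime degree is $\cL$-neutral. Its fundamental group contains no conjugate of these elements. By the reduction and Lemma~\ref{neutral basic}, we may therefore assume that $\cG\subset F_M$.

\smallskip
Recall that $F_M$ is free. Given $g\in F_M\smallsetminus\{1\}$, consider a graph $\Gamma$, an isomorphism $\pi_1(\Gamma)\cong F_M$, and a cyclically reduced closed edge-path representing the conjugacy class of $g$. The \emph{defect} of the path is its length minus the number of distinct vertices it visits. Let $\kappa(M,g)\geqslant0$ be the least defect over all these choices. This number is unchanged by automorphisms of $F_M$.

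We argue by induction on the maximum of $\kappa(M,g)$ over $g\in\cG$. There is nothing to prove when $\cG$ is empty.

For each $g\in\cG$, fix a graph $\Gamma$ and a path of least defect. We choose the base point and the isomorphism so that the path represents $g$ itself. A shortest closed subpath is an embedded cycle. It is the whole path if $\kappa(M,g)=0$, and a proper subpath otherwise. Let $u_g\in F_M$ be an element in the conjugacy class that it represents. Its class in $H_1(F_M;\Z)=H_1(\Gamma;\Z)$ is non-zero.

By Proposition~\ref{detect}, there is one fibration of $M$ for which none of the classes of the elements $u_g$ is cyclotomic. Apply Proposition~\ref{unwrap} to these elements one after another. We obtain an $\cL$-neutral cover $M'\to M$ whose fundamental group contains no $G$-conjugate of any $u_g$.

Suppose that $g'=kgk^{-1}$ lies in $\pi_1(M')$, where $g\in\cG$ and $k\in G$. Then $g$ lies in the subgroup $k^{-1}F_{M'}k$, which has finite index in $F_M$ by Lemma~\ref{neutral basic}. So the chosen path lifts to a closed path in the corresponding cover of $\Gamma$. The lift of the chosen subpath is not closed, since this subgroup contains no conjugate of $u_g$.

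If $\kappa(M,g)=0$, this is a contradiction, and there is no such $g'$. Otherwise the lifted path has the same length as the original one and visits strictly more vertices. Hence $\kappa(M',g')<\kappa(M,g)$. The reduction and the inductive hypothesis finish the proof.
\end{proof}

\begin{thm}\label{main}
Every closed hyperbolic $3$-manifold $M$ has a tower of finite covers $M\leftarrow M_1\leftarrow M_2\leftarrow\cdots$ such that
\begin{enumerate}
\item the injectivity radius of $M_n$ tends to infinity;
\item $b_1(M_n)=b_1(M_1)$ for all $n$;
\item for every prime $\ell$, the map $H_1(M_{n+1};\Z_{(\ell)})\to H_1(M_n;\Z_{(\ell)})$ is an isomorphism for all large $n$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $M_1$ be an oriented amply fibred cover, as provided by Theorem~\ref{ample exists}. Suppose that $M_n$ has been constructed. It is amply fibred by Lemma~\ref{ample basic}.

The group $\pi_1(M_n)$ has finitely many non-trivial conjugacy classes of translation length at most $n$. Apply Proposition~\ref{avoid} to a set of representatives, with $\cL$ the set of the first $n$ primes. Let $M_{n+1}$ be the resulting cover.

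The manifold $M_{n+1}$ has no closed geodesic of length at most $n$, which gives (1). Lemma~\ref{neutral basic} gives (2) and (3).
\end{proof}

\begin{rmk}
Being fibred is not enough for this conclusion. Let $\Sigma$ be a closed surface of genus at least two, and consider a descending chain of finite-index subgroups of $\pi_1(\Sigma)\times\Z$ with bounded first Betti number. Their projections to $\pi_1(\Sigma)$ have bounded index, and so are eventually equal to a fixed subgroup. Every member of the chain then contains the commutator subgroup of that subgroup. So the chain has non-trivial intersection.
\end{rmk}

\section{Liu's Theorem}

Liu \cite{Liu20} and, for surfaces with boundary, Hadari \cite{Hadari} proved that a pseudo-Anosov map has a lift to a finite cover with a homological eigenvalue off the unit circle. The main step in Liu's proof shows that the mapping torus has a finite cover whose multivariable Alexander polynomial has Mahler measure greater than $1$. For closed manifolds, Theorem~\ref{ample exists} gives a different proof of this step, and shows that it holds for each factor separately.

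\begin{thm}\label{liu strong}
Every closed hyperbolic $3$-manifold has a finite cover $M_1$ with the following property. For every finite cover $M'$ of $M_1$, the Alexander polynomial of $M'$ is neither zero nor a unit, and each of its irreducible factors in $\Z[H_{M'}]$ has Mahler measure greater than $1$.
\end{thm}
\begin{proof}
Take $M_1$ to be oriented and amply fibred. Then $M'$ is amply fibred too. Its Alexander polynomial is neither zero nor a unit, by Theorem~\ref{alexander}.

The Mahler measure of a non-zero integral Laurent polynomial is at least $1$. By Boyd's theorem \cite{Boyd}, an irreducible one of measure $1$ is, up to a unit, a cyclotomic polynomial evaluated at a monomial $z^h$ with $h\neq0$. Such a polynomial has a factor $z^h-\zeta$ over $\C$, which is excluded by Lemma~\ref{no binomial}.
\end{proof}

\end{document}
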